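# Asymptotic stability of local minimizers for the critical NLS equation on metric graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a non-compact metric graph with a terminal edge the mass-critical NLS energy has no ground state. Pierotti, Soave and Verzini found constrained local minimizers for masses slightly below the critical one. We prove that these standing waves are asymptotically stable, except for at most a sequence of masses: every $H^1$ solution starting near one of them splits, in $H^1$, into a standing wave and a free wave. This holds on every tree with one terminal point and, for almost all edge lengths, on a class of graphs with arbitrarily many cycles. No symmetry or decay of the data is required, and nothing is assumed on the linearized operator. That operator has a slow internal mode, which resonates with the continuous spectrum at an order tending to infinity as the mass becomes critical. We prove the Fermi golden rule at all these orders.

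**AMS Subject Classification.** 35R02; 35Q55; 35B40; 37K40; 81Q35.

## 1. Introduction

Let $\mathcal G$ be a connected non-compact metric graph with finitely many edges and no vertex of degree two. Its compact core $K$ is the union of the bounded edges. We denote by $\Delta$ the Laplacian with continuity and Kirchhoff conditions at the vertices, and by $D$ its domain. The mass-critical NLS equation
$$i\partial_tu+\Delta u+|u|^4u=0 \tag{1.1}$$
is locally well posed in $H^1(\mathcal G)$. It conserves the mass $\int|u|^2$ and the energy
$$E(u)=\frac12\int_{\mathcal G}|u'|^2-\frac16\int_{\mathcal G}|u|^6 .$$
Positive critical points of $E$ at fixed mass solve
$$-\Delta\phi+\lambda\phi=\phi^5, \tag{1.2}$$
and give standing waves $e^{i\lambda t}\phi$.

We always assume that $\mathcal G$ is not a half-line and has a terminal point $o$, that is, a vertex of degree one. By scaling, the edge containing $o$ is $e_0=[0,1]$, with $o=0$. Its other endpoint $v_0$ has degree $m+1\ge3$.

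Adami, Serra and Tilli [1] showed that such a graph has critical mass $\mu_{\mathbb R^+}=\pi\sqrt3/4$, and no ground state at any mass. Pierotti, Soave and Verzini [20] showed that, when there are at least two half-lines, local minimizers exist for all masses slightly smaller than $\mu_{\mathbb R^+}$. Their purpose was to find stable solutions of (1.1). Orbital stability has since been studied on several graphs, see [2, 3, 7], and states concentrating on one edge are analysed in [5].

Orbital stability does not say whether a perturbed wave relaxes. The asymptotic stability of standing waves on graphs was posed as an open problem by Noja [18]. Li and Zhao [15] treated star graphs, for weighted data and nonlinearities of high degree, under spectral hypotheses. We know of no earlier unconditional result for the pure power equation on a Kirchhoff graph with a bounded edge.

Our only assumption is geometric: linear waves in the core can be observed from the half-lines. For $k\ge0$ put $\langle k\rangle=1+k$ and $[f]_k=|f|+|f'|/\langle k\rangle$. Let $f_j$ be the restriction of $f$ to the $j$-th half-line, $j=1,\dots,J$.

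**(H)** There are $\beta\in[0,1/2)$ and $C>0$ such that
$$\sup_K\,[f]_k\le C\langle k\rangle^{\beta}\Big(\max_j\,[f_j]_k(0)+\langle k\rangle^{-1}\|f''+k^2f\|_{L^1(K)}\Big)$$
for all $k\ge0$ and all continuous $f$ that are locally $H^2$ on each closed edge and satisfy the Kirchhoff condition at every vertex other than $o$.

**Theorem 1.1.** *Let $\mathcal G$ satisfy (H). There is an analytic curve $(\bar\lambda,\infty)\ni\lambda\mapsto\phi_\lambda$ of positive solutions of (1.2), concentrating at $o$, with the following properties.*

1. *The mass $M(\lambda)$ of $\phi_\lambda$ increases strictly to $\mu_{\mathbb R^+}$, and $\phi_\lambda$ is a local minimizer of $E$ at fixed mass.*
2. *There is a set $\Sigma$ with no finite accumulation point such that, for each $\lambda_*\in(\bar\lambda,\infty)\setminus\Sigma$, the following holds. If $\varepsilon=\|u_0-\phi_{\lambda_*}\|_{H^1}$ is small enough, the solution of (1.1) with datum $u_0$ is global, and there are $\lambda_+>\bar\lambda$, $u_+\in H^1(\mathcal G)$ and a real function $\theta$ such that*
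$$\|u(t)-e^{i\theta(t)}\phi_{\lambda_+}-e^{it\Delta}u_+\|_{H^1}+\|u(t)-e^{i\theta(t)}\phi_{\lambda_+}\|_{L^\infty}\to0\quad\text{as }t\to+\infty.$$
*Moreover, $|\lambda_+-\lambda_*|+\|u_+\|_{H^1}\le C(\lambda_*)\,\varepsilon$.*

To describe graphs satisfying (H), call *circuit* either a cycle or a simple path joining two terminal points. Let $K_0$ be the smallest connected subgraph containing all cycles and all terminal points.

**Proposition 1.2.** *Assumption (H) holds in the following cases.*

1. *$\mathcal G$ is a tree with exactly one terminal point, and the lengths are arbitrary.*
2. *Each non-terminal vertex of $K_0$ belongs to an edge outside $K_0$, each circuit has at least four edges other than $e_0$, and the lengths of the bounded edges other than $e_0$ lie outside a null set.*

The first case contains the model graph of [20], a line with one pendant. An example of the second is a square with a half-line at each corner and a pendant at one of them. Graphs with cycles are trapping: for generic lengths their resonances come arbitrarily close to the real axis [9].

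**Corollary 1.3.** *Let $\mathcal G$ be a tree with exactly one terminal point. For $\mu$ close to $\mu_{\mathbb R^+}$, the positive local minimizer of mass $\mu$ constructed in [20] is unique. It is asymptotically stable, except for at most a sequence of masses tending to $\mu_{\mathbb R^+}$.*

We make no claim for the frequencies in $\Sigma$, for graphs without terminal points, or for graphs violating (H), such as those with a loop. The proof has three steps.

**Step 1: the spectrum.** The linearization at $\phi_\lambda$ has exactly one pair of nonzero eigenvalues $\pm\Omega$, and $\Omega/\lambda\asymp\sqrt\lambda\,e^{-\sqrt\lambda}$. The first harmonic of this internal mode to reach the continuous spectrum therefore has order $N\asymp e^{\sqrt\lambda}/\sqrt\lambda$.

**Step 2: the Fermi golden rule at order $N$.** One has to show that this harmonic radiates. The mechanism goes back to [22, 6, 23]. At high order the condition is usually assumed [13, 12], or obtained by varying the nonlinearity [4]. For solitons on the line it was verified at order two by Martel [16]. Cuccagna and Maeda [11] used analyticity in the exponent to verify it generically at order three, under a numerically supported hypothesis, and conjectured it at order four.

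We also use analyticity. The new point is to keep $N$ fixed and continue the radiation amplitude *through the threshold*, all the way to $\lambda=\infty$. There nothing radiates, but the amplitude survives as the coefficient of an exponential tail, and we can show that it is not zero.

**Step 3: the dynamics.** We use a refined profile in the sense of Cuccagna and Maeda (see [11]) and smoothing estimates in the energy space, as in Mizumachi [17]. The phase is handled by a device of Buslaev and Perelman [6]. The decay of the internal mode is read from the mass flux on one half-line.

Section 2 proves Proposition 1.2. Section 3 constructs the curve $\phi_\lambda$. Sections 4, 5 and 6 carry out the three steps, and Appendix A proves the smoothing estimates.

## 2. Proof of Proposition 1.2

Let $\varepsilon$ be the quantity in parentheses in (H), and $S=\sup_K[f]_k$. On each bounded edge $e$, variation of constants gives, uniformly in $k\ge0$,
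$$\sup_e\,[f]_k\le C\big([f]_k(x)+\varepsilon\big)\qquad\text{for all }x\in e. \tag{2.1}$$
The edges outside $K_0$ form trees, each attached to $K_0$ at one vertex, whose other ends are all half-lines. Moving inwards with the vertex conditions and (2.1), we get $[f]_k\le C\varepsilon$ on all bounded edges outside $K_0$. In the first case $K_0=\{o\}$, so (H) holds with $\beta=0$.

In the second case we obtain $|f(v)|\le C\varepsilon$ at each non-terminal vertex of $K_0$. We may assume that $S/\varepsilon$ exceeds a large constant. Suppose $[f]_k\ge cS$ on an edge with a non-terminal endpoint $v$. By the Kirchhoff condition and (2.1), $[f]_k\ge c'S$ on another edge at $v$, which must lie in $K_0$. Start from an edge where $S$ is attained and continue in both directions. This produces a circuit on which $[f]_k\ge cS$.

Let $e\ne e_0$ belong to this circuit, and let $|e|$ be its length. If $e$ has no terminal point, then
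$$f(x)=f'(0)k^{-1}\sin kx+O(\varepsilon),\qquad |f'(0)|\ge c\langle k\rangle S.$$
If $0$ is a terminal point of $e$, then $f(x)=f(0)\cos kx+O(\varepsilon)$ with $|f(0)|\ge cS$. In both cases $f(|e|)=O(\varepsilon)$, so
$$S\,\frac{\langle k\rangle}{k}\,|\sin(2k|e|)|\le C\varepsilon, \tag{2.2}$$
where the left side is extended by continuity to $k=0$.

Let $l_1,\dots,l_4$ be the lengths of four such edges. Since $\sum q^{-6/5}<\infty$, the Borel–Cantelli lemma gives, for almost all lengths,
$$\max_{i=2,3,4}\operatorname{dist}(ql_i/l_1,\mathbb Z)\ge c\,q^{-2/5}\qquad\text{for all integers }q\ge1.$$
Let $q$ be an integer nearest to $2kl_1/\pi$. If $q\ge1$, it follows that $\max_i|\sin2kl_i|\ge c\langle k\rangle^{-2/5}$. If $q=0$, then $k^{-1}\sin 2kl_1\ge c$. There are finitely many circuits, so (2.2) gives (H) with $\beta=2/5$. ∎

## 3. Direct analysis of the branch of local minimizers

We write $\langle f,g\rangle=\int fg$, without conjugation, and $\perp$ refers to this pairing. Let $\mathcal G_\ell$ be $\mathcal G$ dilated by a large factor $\ell$, and let $d$ be the distance from $o$ in $\mathcal G_\ell$. Constants in estimates on $\mathcal G_\ell$ do not depend on $\ell$.

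Testing against $e^{\frac32\min(d,R)}\bar f$ and letting $R\to\infty$ gives the Agmon estimate
$$\|e^{3d/4}f\|_{H^1}\le C\|e^{3d/4}(-\Delta+W)f\|_{L^2},\qquad f\in D, \tag{3.1}$$
for every bounded potential $W$ with $\operatorname{Re}W\ge3/4$.

For complex $\nu$ near $1$, set $s=\sqrt\nu$ and
$$Q_\nu(x)=(3\nu)^{1/4}\cosh^{-1/2}(2sx).$$
Let $\tilde Q_\nu=\chi(x/\ell)Q_\nu$ on $e_0$, and $\tilde Q_\nu=0$ elsewhere. Here $\chi\ge0$ is a cutoff equal to $1$ near $0$ and to $0$ near $1$.

**Lemma 3.1.** *There is $r_0>0$ such that, for large $\ell$ and $|\nu-1|\le r_0$, the equation $-\Delta\Phi+\nu\Phi=\Phi^5$ on $\mathcal G_\ell$ has a unique solution $\Phi=\Phi_\nu$ in an $H^1$ ball of fixed radius around $\tilde Q_1$. It is holomorphic in $\nu$ and, uniformly in $\nu$,*
$$\|\Phi-\tilde Q_\nu\|_{H^1}\to0\ \text{ as }\ell\to\infty,\qquad \|e^{3d/4}\Phi\|_{H^1}\le C .$$
*The operator $L_+=-\Delta+\nu-5\Phi^4$, and the restriction of $L_-=-\Delta+\nu-\Phi^4$ to $\Phi^\perp$, have inverses uniformly bounded from $L^2$ to $H^1$. For real $\nu$ we have $\Phi>0$ and $L_-\ge0$, and $L_+$ has exactly one negative eigenvalue.*

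*Proof.* On the Neumann half-line, $-\partial_x^2+1-5Q_1^4$ is invertible with one negative eigenvalue, and $-\partial_x^2+1-Q_1^4$ is nonnegative with kernel spanned by $Q_1$; see [24]. By Dirichlet–Neumann bracketing at $v_0$, the spectra below $1/2$ of the corresponding operators on $\mathcal G_\ell$, with $\tilde Q_1$ in place of $Q_1$, converge to those on the half-line.

The map $(u,\nu)\mapsto-\Delta u+\nu u-u^5$ is holomorphic from $H^1\times\mathbb C$ to $H^{-1}$, with bounds independent of $\ell$. It is $o(1)$ at $(\tilde Q_\nu,\nu)$, and its differential in $u$ at $(\tilde Q_1,1)$ is uniformly invertible. The contraction principle gives $\Phi$. The operators $L_+$ and $L_-+\langle\Phi,\cdot\rangle\Phi$ are uniformly invertible at $\nu=1$, hence for $|\nu-1|\le r_0$.

Since $\Phi$ is uniformly small on $\{d>R\}$ for large $R$, the decay follows from (3.1) with $W=\nu-\Phi^4\mathbf 1_{\{d>R\}}$. For real $\nu$ the negative part $\Phi^-$ is uniformly small, and testing the equation against it gives $\Phi^-=0$. The maximum principle gives $\Phi>0$, and so $L_-\ge0$. ∎

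We shall decrease $r_0$ finitely many times. By uniqueness, the formula
$$\phi_\lambda(x)=\ell^{1/2}\Phi_\nu(\ell x),\qquad\lambda=\ell^2\nu,$$
defines one analytic curve for large $\lambda$, and $M(\lambda)=\langle\Phi,\Phi\rangle\to\mu_{\mathbb R^+}$. Put $\Psi=\partial_\nu\Phi=-L_+^{-1}\Phi$.

**Lemma 3.2.** *Uniformly for complex $|\nu-1|\le r_0$,*
$$\langle\Psi,\Phi\rangle=\Big(2\sqrt3\,\frac{m-1}{m+1}+o(1)\Big)\ell^2e^{-2s\ell}\qquad\text{as }\ell\to\infty. \tag{3.2}$$

*Proof.* On $\mathcal G_\ell\setminus e_0$ the potential $\Phi^4$ tends to zero uniformly. Compare $\Phi$ there with $\Phi(\ell)e^{-sx}$, placed on the $m$ edges issuing from $v_0$ and cut off at distance $c\ell$. The difference vanishes at $v_0$. By coercivity it is $o(|\Phi(\ell)|)$ in $H^1$, and then in $H^2$ on each edge. The Kirchhoff condition gives, for the derivative along $e_0$,
$$\Phi'(\ell)=-(ms+o(1))\Phi(\ell).$$
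Also, $\int_{\mathcal G_\ell\setminus e_0}|\Phi|^2=O(|\Phi(\ell)|^2)$.

On $e_0$ we have $(e^{sx}(s\Phi-\Phi'))'=e^{sx}\Phi^5$, and the same identity holds for $Q_\nu$. Now $Q_\nu\sim c_0s^{1/2}e^{-sx}$ with $c_0^2=2\sqrt3$. By dominated convergence, $e^{s\ell}(s\Phi-\Phi')(\ell)\to2c_0s^{3/2}$. Hence
$$\Phi(\ell)=\Big(\frac{2c_0s^{1/2}}{m+1}+o(1)\Big)e^{-s\ell}.$$
Cauchy's estimates in $\nu$ then give
$$\Psi(\ell)=\frac{\ell}{2s}(-1+o(1))\Phi(\ell),\qquad \Psi'(\ell)=\frac\ell{2s}(ms+o(1))\Phi(\ell),$$
and $\int_{\mathcal G_\ell\setminus e_0}\Psi\Phi=O(\ell|\Phi(\ell)|^2)$.

On $e_0$ the function $y=(\Phi/2+x\Phi')/(2\nu)$ solves $L_+y=-\Phi$, with $y'(0)=0$ and
$$y(\ell)=\frac\ell{2s}(-m+o(1))\Phi(\ell),\qquad y'(\ell)=\frac{\ell}{2s}(s+o(1))\Phi(\ell).$$
We have $(\Psi y'-\Psi'y)'=(\Psi-y)\Phi$ and $\int_0^\ell y\Phi=\ell\Phi(\ell)^2/(4\nu)$. Therefore
$$\langle\Psi,\Phi\rangle=\frac{\ell^2}{4s}\big(m^2-1+o(1)\big)\Phi(\ell)^2,$$
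which is (3.2). ∎

Thus $M'(\lambda)>0$ for large $\lambda$. Together with Lemma 3.1, this makes $L_+$ and $L_-$ coercive on $\phi_\lambda^\perp$, and Theorem 1.1(1) follows. The energy argument of [24, 14] shows that solutions starting near $\phi_\lambda$ are global, with
$$\sup_t\inf_\theta\|u(t)-e^{i\theta}\phi_\lambda\|_{H^1}\le C(\lambda)\|u_0-\phi_\lambda\|_{H^1}. \tag{3.3}$$

The next lemma identifies the minimizers of [20].

**Lemma 3.3.** *Let $u_n$ be positive solutions of (1.2), with frequencies $\lambda_n$ and masses $\mu_n\uparrow\mu_{\mathbb R^+}$. Suppose $E(u_n)\to0$ and $\int_Ku_n^2\ge c>0$. Then $\lambda_n\to\infty$, and for large $n$ the function $u_n$ lies on the curve constructed above at one of the terminal points.*

*Proof.* We use the sharp Gagliardo–Nirenberg inequality of [1]. For $u$ of mass $\mu$ it gives
$$E(u)\ge\tfrac12\big(1-\mu^2/\mu_{\mathcal G}^2\big)\|u'\|_{L^2}^2,$$
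where $\mu_{\mathcal G}=\mu_{\mathbb R^+}$ for our graphs, and $\mu_{\mathcal G}=2\mu_{\mathbb R^+}$ for stars with at least two half-lines.

Suppose a subsequence is bounded in $H^1$. It has a weak limit $u\ne0$, and the Brezis–Lieb lemma gives $E(u)+E(u_n-u)\to0$. Both terms are nonnegative for large $n$. So $E(u)=0$, and $u$ is a ground state of mass $\mu_{\mathbb R^+}$, contrary to [1]. Hence $\lambda_n\mu_n=2\|u_n'\|_{L^2}^2-6E(u_n)\to\infty$.

Rescale $u_n$ to a solution $U_n$ of frequency $1$. Then $\|U_n'\|_{L^2}^2\to\mu_{\mathbb R^+}/2$ and $\max U_n\ge1$. Around maximum points, a subsequence converges locally to a nonzero $H^1$ solution $U$ on a star, possibly a line or a half-line.

The identities $U'^2-U^2+U^6/3=0$ and $\int (U'^2+U^2)=\int U^6$ give $E(U)=0$. Since the mass of $U$ is at most $\mu_{\mathbb R^+}$, the star is a half-line and $U=Q_1$. The $H^1$ norms converge to that of $Q_1$, so the convergence is strong. The uniqueness in Lemma 3.1 now applies. ∎

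## 4. Spectral properties of the linearized operator

For pairs of functions set $\sigma_3(a,b)=(a,-b)$, $\mathcal C(a,b)=(\bar b,\bar a)$ and
$$\mathcal F(a,b)=(-\Delta a-a^3b^2,\ \Delta b+a^2b^3).$$
With $\mathbf u=(u,\bar u)$, equation (1.1) reads $i\partial_t\mathbf u=\mathcal F(\mathbf u)$. The linearization at $A_0=(\phi_\lambda,\phi_\lambda)$ is
$$\mathcal H=\mathcal H_\lambda=\mathcal H^0+V,\qquad\mathcal H^0=\sigma_3(-\Delta+\lambda),\qquad V=\phi_\lambda^4\begin{pmatrix}-3&-2\\2&3\end{pmatrix}.$$
It anticommutes with $\mathcal C$. In the coordinates $(a,b)=(p+q,p-q)$ it acts as $(p,q)\mapsto(L_-q,L_+p)$. We keep the same letters for the rescaled objects on $\mathcal G_\ell$.

Since $M'\neq0$, the generalized kernel is spanned by $\sigma_3A_0$ and $\partial_\lambda A_0$. On its invariant complement $\{p\perp\phi_\lambda,\ q\perp\partial_\lambda\phi_\lambda\}$, the conserved form $\langle L_+p,\bar p\rangle+\langle L_-q,\bar q\rangle$ is equivalent to the squared $H^1$ norm. So $\mathcal H$ is self-adjoint there with respect to this form. Its spectrum is real, and the essential spectrum is $\{|\omega|\ge\lambda\}$.

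We use the following known fact; see Perelman [19] and Krieger–Schlag [25, Section 2], and also [10] for embedded eigenvalues.

**(Q)** *On $\mathbb R$, the linearization $\mathcal H_\infty$ at $Q_1$ has no nonzero eigenvalue, and $\mathcal H_\infty f=\pm f$ has no nonzero bounded solution.*

**Lemma 4.1.** *There is $c_1>0$ such that, for large $\lambda$, the only eigenvalues with $0<|\omega|\le c_1\lambda$ are two simple ones, $\pm\Omega(\lambda)$. The function $\Omega$ is analytic, and*
$$\Omega/\lambda\asymp\sqrt\lambda\,e^{-\sqrt\lambda},\qquad(\Omega/\lambda)'<0. \tag{4.1}$$
*There is an eigenfunction $\xi=(p+q,p-q)$ for $\Omega$, analytic in $\lambda$, with $p\perp\phi_\lambda$ and $q-\phi_\lambda\perp\phi_\lambda$.*

*Proof.* Work on $\mathcal G_\ell$, with complex $\nu$. Let $P$ be the projection onto $\Phi^\perp$ along $\Phi$, and $B=(L_-|_{\Phi^\perp})^{-1}P$. For $\omega\ne0$ and $\tau=\omega^2$, the eigenvalue problem is $p=\omega L_+^{-1}q$, $L_-q=\tau L_+^{-1}q$. The second equation is equivalent to
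$$q\in\mathbb C\Phi+\tau BL_+^{-1}q,\qquad\langle\Psi,q\rangle=0 .$$
For $|\tau|$ below a fixed constant we get, up to a factor, $q=(1-\tau BL_+^{-1})^{-1}\Phi$. The remaining condition is
$$\langle\Psi,\Phi\rangle=\tau\,(I+O(\tau)),\qquad I=\langle\Psi,B\Psi\rangle. \tag{4.2}$$

At $\nu=1$ we have $I\ge\|P\Psi\|_{L^2}^4/\langle L_-P\Psi,P\Psi\rangle\ge c>0$, because $\Psi-\partial_\nu\tilde Q_\nu\to0$ and $\langle\Psi,\Phi\rangle\to0$. Hence $|I|\ge c/2$ for $|\nu-1|\le r_0$. So (4.2) has exactly one small root $\tau(\nu)$, which is holomorphic, and positive for real $\nu$.

By (3.2), $|\ell^{-2}e^{2s\ell}\tau|$ is bounded above and below. Cauchy's estimate gives $\partial_\nu\log(\sqrt\tau/\nu)=-\ell/2+O(1)$ at $\nu=1$. Since $\Omega/\lambda=\sqrt\tau/\nu$, this proves (4.1). ∎

By (3.1), $\xi$ satisfies the same decay estimate as $\Phi$, also for complex $\nu$.

**Lemma 4.2.** *For large $\lambda$, the only eigenvalues of $\mathcal H$ are $0$ and $\pm\Omega$, and $\mathcal Hf=\pm\lambda f$ has no nonzero bounded solution.*

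*Proof.* Otherwise, along a sequence $\ell\to\infty$ with $\nu=1$, there are $\omega\ge c_1$ and $f=(a,b)\ne0$ with
$$(-\Delta+1-\omega)a=g:=\Phi^4(3a+2b),\qquad(-\Delta+1+\omega)b=\Phi^4(2a+3b).$$
Here $f\in L^2$, or else $\omega=1$ and $f$ is bounded. Normalize $\|\Phi^2f\|_{L^2}=1$. Then
$$\|b'\|_{L^2}^2+(1+\omega)\|b\|_{L^2}^2\le C.$$

*Case $\omega\le1$.* Testing the first equation against $\bar a$ gives $\|a'\|_{L^2}\le C$, and $(1-\omega)\|a\|_{L^2}^2\le C$ if $\omega<1$. For $\omega=1$ this is legitimate because $a'$ decays exponentially. Hence $|a|\le C(1+d)^{1/2}$.

A subsequence converges locally to a solution of $\mathcal H_\infty f=\omega_\infty f$ on the Neumann half-line, with $\|Q_1^2f\|_{L^2}=1$. If $\omega_\infty<1$, the limit is in $L^2$. If $\omega_\infty=1$, it is bounded, since $a'\in L^2$ and $a''$ decays exponentially. Its even extension contradicts (Q).

*Case $\omega=1+\kappa^2>1$.* We have
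$$\int_{\{d\ge x\}}(1+d-x)|g|\le Ce^{-3x/2},\qquad \frac{|\sin\kappa t|}{\kappa}\le C\,\frac{1+t}{\langle\kappa\rangle}\quad(t\ge0).$$
On each half-line $a(x)=-\int_x^\infty\kappa^{-1}\sin(\kappa(y-x))\,g(y)\,dy$. So $\langle\kappa\rangle|a|+|a'|\le Ce^{-3\ell/2}$ there.

Apply (H), with $k=\ell\kappa$, to the following function on $\mathcal G$. Outside $e_0$ it equals $a(\ell\,\cdot)$. On $e_0$ it is the solution of $h''+k^2h=0$ having the same Cauchy data at $v_0$ as $a(\ell\,\cdot)$. The quantity in parentheses in (H) is at most $C\ell e^{-3\ell/2}/\langle k\rangle$. Therefore
$$|a|+|a'|/\langle\kappa\rangle\le C\ell e^{-3\ell/2}$$
outside $e_0$, and at the endpoint $\ell$ of $e_0$. Variation of constants from that endpoint gives
$$|a(x)|\le C\ell^2e^{-3\ell/2}+C\langle\kappa\rangle^{-1}e^{-3x/2}\qquad\text{on }e_0.$$
The normalization forces $\kappa$ to stay bounded. In the limit we obtain an $L^2$ eigenfunction of $\mathcal H_\infty$ with eigenvalue at least $1$, which again contradicts (Q). ∎

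Let $\chi_j$ be a smooth cutoff on the $j$-th half-line, equal to $0$ near the vertex and to $1$ for $x\ge1$. Put $\rho=\sum_j\chi_jx$. For $\gamma\in\mathbb R$, let $L^2_\gamma$, $H^1_\gamma$, $D_\gamma$ be the spaces of functions $f$ such that $e^{\gamma\rho}f$ belongs to $L^2$, $H^1$, $D$, respectively.

**Lemma 4.3.** *Let $\lambda$ be large, $0<\gamma\le\sqrt\lambda$, $\kappa\in i\mathbb R\cup[0,\gamma)$ and $\omega=\lambda-\kappa^2\ne\Omega$. For each $F\in L^2_\gamma$, the equation $(\mathcal H_\lambda-\omega)f=F$ has a unique solution of the form*
$$f=f^\sharp+\sum_jc_j\chi_je^{-\kappa x}(1,0),\qquad f^\sharp\in D_\gamma,\quad c\in\mathbb C^J. \tag{4.3}$$
*With $\gamma$ fixed, the operator $F\mapsto(f^\sharp,c)$ extends holomorphically to complex parameters near $(\lambda,\kappa)$.*

*Proof.* The map $T:(f^\sharp,c)\mapsto(\mathcal H_\lambda-\omega)f$ is bounded and holomorphic in $(\lambda,\kappa)$. It suffices to show that it is injective and Fredholm of index zero.

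The potential is a compact perturbation. Replacing the vertex conditions by the same number of Dirichlet conditions does not change the index. The problem then decouples, and each bounded edge contributes index zero.

On a half-line the decoupled map is bijective. For the second component this holds because $\lambda+\omega>\gamma^2$. For the first, since $|\operatorname{Re}\kappa|<\gamma$, integration from infinity gives the unique solution in $e^{-\gamma x}H^2$. The Dirichlet condition then fixes the multiple of $e^{-\kappa x}$.

For $\kappa\ge0$, injectivity follows from Lemma 4.2. For $\kappa=\pm ik\ne0$, Green's formula for the symmetric expression $\sigma_3(\mathcal H-\omega)$ gives $k\sum|c_j|^2=0$ on the kernel, and Lemma 4.2 applies again. ∎

Write $R(\omega)=(\mathcal H-\omega)^{-1}$. Let $P_d$ and $P_\pm$ be the spectral projections for $\{0,\pm\Omega\}$ and $\pm[\lambda,\infty)$, so that $\mathcal CP_+=P_-\mathcal C$. Let $\Pi(a,b)=(a,0)$. The next result is proved in Appendix A.

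**Proposition 4.4.** *Fix a large $\lambda$. For all small $\delta>0$ the following hold.*

*(a) $P_+-\Pi$ is bounded from $L^2_{-\delta}$ to $H^1_\delta$.*

*(b) $R(\omega)P_+:H^1_\delta\to H^1_{-\delta}$ is uniformly bounded for $\operatorname{Im}\omega>0$, and continues holomorphically across $\mathbb R\setminus\{\lambda\}$. Call the continuation $R_+(\omega)$.*

*(c) Let $G\in H^1_\delta$, $\omega\in\mathbb R\setminus\{\lambda\}$ and $\zeta\in C^1[0,T]$. Suppose $f=P_+f$ solves $i\partial_tf=\mathcal Hf+P_+(F_1+F_2+\zeta G)$ on $[0,T]$. Then, with $C$ independent of $T$,*
$$\|f+\zeta R_+(\omega)G\|_{L^2_tH^1_{-\delta}}\le C\big(\|f(0)\|_{H^1}+\|F_1\|_{L^1_tH^1}+\|F_2\|_{L^2_tH^1_\delta}+\|\zeta\|_{L^\infty}+\|i\dot\zeta-\omega\zeta\|_{L^2}\big).$$

## 5. A continuation argument for the Fermi golden rule

By (4.1), for each large integer $N$ there is a unique $\lambda_N$ with $N\Omega(\lambda_N)=\lambda_N$, and $\lambda_N\uparrow\infty$. Fix $N$. For $\lambda\ge\lambda_{N-1}$ and $2\le n\le N$, put $\kappa_n=\sqrt{\lambda-n\Omega}\ge0$, with one exception: if $\lambda<\lambda_N$, put
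$$\kappa_N=-ik,\qquad k=\sqrt{N\Omega-\lambda}.$$

We define the harmonics $A_n=(a_n,b_n)$ of the internal mode. Recall that $A_0=(\phi_\lambda,\phi_\lambda)$, and set $A_1=\xi$. For $2\le n\le N$, let $\mathcal N_n$ be the coefficient of $z^n$ in $(a^3b^2,-a^2b^3)$, where $(a,b)=\sum_{l<n}A_lz^l$. Let $A_n$ be the solution of
$$(\mathcal H-n\Omega)A_n=\mathcal N_n \tag{5.1}$$
of the form (4.3), with $\kappa=\kappa_n$ and $\gamma=\sqrt\lambda$.

This is well defined. Each monomial in $\mathcal N_n$ contains at least two factors $b_l=O(e^{-3\gamma\rho/4})$, and the $a_l$ are bounded, so $\mathcal N_n\in L^2_\gamma$. The argument tolerates a slow exponential growth of the $a_l$. Hence, by Lemma 4.3, the construction is holomorphic in any local parameter in which $\lambda,\kappa_2,\dots,\kappa_N$ are holomorphic.

Let $c(\lambda)\in\mathbb C^J$ be the vector in (4.3) for $A_N$. For $\lambda<\lambda_N$ it is the amplitude of the outgoing waves $e^{ikx}$, and the Fermi golden rule is the condition $c(\lambda)\ne0$.

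**Proposition 5.1.** *For every large $N$, the function $c$ has finitely many zeros in $(\lambda_{N-1},\lambda_N)$.*

The proof rests on two lemmas in which $N$ is fixed and $\lambda=\ell^2\to\infty$, so that all the $A_n$ are in $H^1$. In both we work on $\mathcal G_\ell$ with $\nu=1$. There $\Omega\asymp\ell e^{-\ell}$.

**Lemma 5.2.** *For $n\le N$ we have $\|A_n-\frac1{n!}(\Phi,(-1)^n\Phi)\|_{H^1}\to0$ as $\ell\to\infty$.*

*Proof.* We compute with series in $z$ modulo $z^{N+1}$. Let $(a,b)=\sum_{n\le N}A_n(z/\Omega)^n$. The equations for the $A_n$ say that
$$(-\Delta+1-\Omega z\partial_z)a=a^3b^2,\qquad(-\Delta+1+\Omega z\partial_z)b=a^2b^3. \tag{5.2}$$
Pairing the first with $b$ and the second with $a$, and subtracting, we get $\langle a,b\rangle=\langle\Phi,\Phi\rangle$.

Define $\vartheta(z)$ by $e^{2\vartheta}=\langle a,\Phi\rangle/\langle b,\Phi\rangle$ and $\vartheta(0)=0$. Then define series $\nu(z)$, $p$, $r$, $h$ by
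$$\nu(z)=1-\Omega z\partial_z\vartheta,\qquad a=e^{\vartheta}(p+\Omega r),\qquad b=e^{-\vartheta}(p-\Omega r),\qquad p=\Phi_{\nu(z)}+\Omega^2h.$$
We have $r\perp\Phi$ and $r_0=h_0=0$. The normalization of $\xi$ gives $\nu_1=-1$. With $W=(p^2-\Omega^2r^2)^2$, the equations become
$$(-\Delta+\nu(z)-W)p=\Omega^2z\partial_zr,\qquad(-\Delta+\nu(z)-W)r=z\partial_zp,$$
$$\langle p,p\rangle-\Omega^2\langle r,r\rangle=\langle\Phi,\Phi\rangle.$$

Write $O_*$ for a number, or an element of $H^1$, bounded by some power of $\ell$. We prove by induction that $\nu_n,r_n,h_n=O_*$. The derivatives $\partial_\nu^l\Phi$ at $\nu=1$ are bounded in $H^1$. By (3.2) and Cauchy's estimates on a circle of radius $1/\ell$,
$$\Omega^{-2}\partial_\nu^l\langle\Phi_\nu,\Phi_\nu\rangle\big|_{\nu=1}=O(\ell^{l-1}),\qquad l\ge1.$$

Subtract the equation of $\Phi_{\nu(z)}$ from the first equation, and divide the first and third equations by $\Omega^2$. Terms involving only earlier coefficients are $O_*$. The coefficients of $z^n$ therefore satisfy
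$$L_+h_n=nr_n+O_*,\qquad L_-r_n=n\nu_n\Psi+n\Omega^2h_n+O_*,$$
$$\Omega^{-2}\langle\Psi,\Phi\rangle\,\nu_n+\langle\Phi,h_n\rangle=O_* .$$
Since $r_n=BL_-r_n$, the first two equations give $\|r_n\|_{H^1}+\|h_n\|_{H^1}\le C|\nu_n|+O_*$, and
$$\langle\Phi,h_n\rangle=-n\langle\Psi,r_n\rangle+O_*=-\big(n^2I+O(\Omega^2)\big)\nu_n+O_* .$$
By (4.2), the third equation becomes
$$\big((1-n^2)I+O(\Omega^2)\big)\nu_n=O_* .$$
As $I\ge c>0$, we obtain $\nu_n=O_*$ for $n\ge2$. For $n=1$ this is already known, so the induction is complete.

Now replace $z$ by $\Omega z$, and recall that $\Omega$ is exponentially small. Coefficient by coefficient,
$$\vartheta(\Omega z)=-\sum_{n\ge1}\frac{\nu_n\Omega^{n-1}}nz^n=z+o(1),\qquad (p\pm\Omega r)(\Omega z)=\Phi+o(1).$$
Hence $\sum A_nz^n=(e^z\Phi,e^{-z}\Phi)+o(1)$. ∎

**Lemma 5.3.** *We have $c(\lambda)\ne0$ for all sufficiently large $\lambda$.*

*Proof.* Let now $(a,b)=\sum_{n\le N}A_nz^n$. By (5.2), $(-\Delta+1+n\Omega)b_n$ is the coefficient of $z^n$ in $a^2b^3$. For $n\ge1$ each of its monomials has a factor $b_l$ with $l<n$, and the other factors are bounded by Lemma 5.2. By (3.1) and induction, $\|e^{3d/4}b_n\|_{H^1}\le C$.

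Let $\kappa=\kappa_N$, so that $\kappa\to1^-$. The function $g=(-\Delta+\kappa^2)a_N$ is the coefficient of $z^N$ in $a^3b^2$. Hence $|g|\le Ce^{-3d/2}$. By Lemma 5.2, $g\to Q_1^5/N!$ locally uniformly on $e_0$.

Let $\psi\in\sum_j\chi_je^{\kappa x}+D$ solve $(-\Delta+\kappa^2)\psi=0$. It is positive by the maximum principle. After dividing by $\psi(o)$, we have $\psi=\cosh\kappa x$ on $e_0$.

At a vertex $v$, positivity at distance one bounds each outgoing derivative of $\psi$ from below by $-C\psi(v)$. The Kirchhoff condition then bounds it from above by $C\psi(v)$. Thus $\psi(x)\le C\psi(v)e^x$ along each edge issuing from $v$, and so $\psi\le Ce^d$ on $\mathcal G_\ell$. By dominated convergence,
$$\langle g,\psi\rangle\to\frac1{N!}\int_0^\infty Q_1^5(x)\cosh x\,dx>0 .$$
If $c(\lambda)=0$, then $a_N\in e^{-x}H^2$ on each half-line. Since $\kappa<1$, integration by parts gives $\langle g,\psi\rangle=0$. This is impossible for large $\ell$. ∎

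*Proof of Proposition 5.1.* Define $\lambda(t)$ by $1-N\Omega/\lambda=t^2$. By (4.1) it is a holomorphic function of $t^2$ near the relevant real interval. Let $t$ run along the imaginary axis from $-i(N-1)^{-1/2}$ to $0$, and then along the real axis from $0$ to $1$, with the two endpoints excluded. Then $\lambda(t)$ runs through $(\lambda_{N-1},\infty)$, and $\kappa_N=t\sqrt{\lambda(t)}$.

The other $\kappa_n$ do not vanish on this path, so $c$ is holomorphic in $t$ near it, including at $t=0$. By Lemma 5.3, $c$ is not identically zero. Its zeros on the path are therefore isolated.

It remains to exclude accumulation at $\lambda_{N-1}$. There we use the parameter $t'$ given by $t'^2=1-(N-1)\Omega/\lambda$. The numbers $\lambda,\kappa_2,\dots,\kappa_N$ are holomorphic at $t'=0$, and so is $c$. ∎

We take $\bar\lambda=\lambda_{N_0}$ with $N_0$ large. The set $\Sigma$ consists of the points $\lambda_N$ and of the zeros in Proposition 5.1, for $N>N_0$.

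## 6. Proof of Theorem 1.1

Part 1 was proved in Section 3. Fix $\lambda_*\in(\lambda_{N-1},\lambda_N)\setminus\Sigma$, and then a small $\delta>0$. From now on constants may depend on $\lambda_*$.

### 6.1. The refined profile

**Lemma 6.1.** *For $\lambda$ near $\lambda_*$ there is a polynomial*
$$\mathbf U(\lambda,z)=(U,\bar U)=A_0+z\xi+\bar z\,\mathcal C\xi+\sum_{2\le n+l<N}z^n\bar z^lU_{nl}$$
*whose coefficients are smooth functions of $\lambda$ with values in $D_{3\delta}$. There are also polynomials $\Theta,\Lambda$ (real) and $\Xi$ (complex) in $z,\bar z$, of order $O(|z|^2)$ and smooth in $\lambda$, with the following property. Set $X=-i\Omega(\lambda) z+\Xi$ and*
$$\mathcal R=\mathcal F(\mathbf U)+(\lambda+\Theta)\sigma_3\mathbf U-i(\Lambda\partial_\lambda+X\partial_z+\bar X\partial_{\bar z})\mathbf U.$$
*Then, in $H^1_{3\delta}$,*
$$\mathcal R=\sum_{n+l=N}z^n\bar z^lG_{nl}(\lambda)+O(|z|^{N+1}),\qquad G_{N0}=-\mathcal N_N .$$

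*Proof.* The terms of degree $0$ and $1$ in $\mathcal R$ vanish. For $2\le n+l<N$, the coefficient of $z^n\bar z^l$ vanishes if
$$(\mathcal H_\lambda-(n-l)\Omega)U_{nl}+\Theta_{nl}\sigma_3A_0-i\Lambda_{nl}\partial_\lambda A_0-i\Xi_{nl}\xi-i\overline{\Xi_{ln}}\,\mathcal C\xi=B_{nl},$$
where $B_{nl}$ is determined by coefficients of lower degree.

If $|n-l|\ge2$, then $(n-l)\Omega$ is in the resolvent set. We set the four scalars equal to zero and solve for $U_{nl}$. If $|n-l|\le1$, we impose $P_dU_{nl}=0$. The four displayed vectors form a basis of the range of $P_d$, so there is again a unique solution. Applying $-\mathcal C$ exchanges the equations $(n,l)$ and $(l,n)$, and uniqueness gives the required reality properties.

Resolvents at points of the resolvent set map $L^2_{3\delta}$ to $D_{3\delta}$ for small $\delta$; see the beginning of Appendix A. By contour integration, so do $P_d$ and the reduced resolvents. This gives the regularity of the coefficients.

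Finally, $\Theta,\Lambda,\Xi,\bar\Xi$ contain no pure power of $z$. The equations $(n,0)$ are therefore (5.1), so $U_{n0}=A_n$ and $G_{N0}=-\mathcal N_N$. ∎

### 6.2. The modulated equation

From here on, $\mathcal H$, $\Omega$, $P_d$, $P_+$, $G_{nl}$ and $A_N$ are taken at $\lambda_*$. By (3.3) and the implicit function theorem, for all $t\ge0$ we can write
$$\mathbf u=e^{i\theta\sigma_3}\big(\mathbf U(\lambda,z)+\boldsymbol\eta\big),\qquad\boldsymbol\eta=(\eta,\bar\eta),\qquad P_d\boldsymbol\eta=0,$$
with $\theta,\lambda,z$ of class $C^1$ and
$$|\lambda-\lambda_*|+|z|+\|\eta\|_{H^1}\le C\varepsilon .$$

Let $\mathfrak m=(\mathfrak m_1,\mathfrak m_2,\mathfrak m_3)=(\dot\theta-\lambda-\Theta,\ \dot\lambda-\Lambda,\ \dot z-X)$ and $\alpha=\dot\theta-\lambda_*$. Then
$$i\partial_t\boldsymbol\eta=\mathcal H\boldsymbol\eta+\alpha\sigma_3\boldsymbol\eta+\mathcal R+\mathcal M+\mathcal E-|\eta|^4\sigma_3\boldsymbol\eta, \tag{6.1}$$
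where
$$\mathcal M=\mathfrak m_1\sigma_3\mathbf U-i(\mathfrak m_2\partial_\lambda+\mathfrak m_3\partial_z+\bar{\mathfrak m}_3\partial_{\bar z})\mathbf U .$$
The term $\mathcal E$ collects the rest of the nonlinearity. Each of its terms is either linear in $\boldsymbol\eta$ with a factor from $\mathbf U-A_0(\lambda_*)$, or at least quadratic in $\boldsymbol\eta$ with a factor from $\mathbf U$. Since $H^1$ is an algebra,
$$\|\mathcal E\|_{H^1_\delta}\le C\varepsilon\|\eta\|_{H^1_{-\delta}},\qquad\big\||\eta|^4\eta\big\|_{H^1}\le C\varepsilon\|\eta\|_{L^\infty}^4 .$$

At $(\lambda,z)=(\lambda_*,0)$, the map $\mathfrak m\mapsto\mathcal M$ is injective and takes values in the range of $P_d$. Applying $P_d$ to (6.1) therefore gives
$$|\mathfrak m|\le C\big(|z|^N+\varepsilon\|\eta\|_{H^1_{-\delta}}\big),\qquad|\alpha|\le C\varepsilon. \tag{6.2}$$
For the same reason, $\|(1-P_d)\mathcal M\|_{H^1_\delta}\le C\varepsilon|\mathfrak m|$.

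Let $f=P_+\boldsymbol\eta$, so that $\boldsymbol\eta=f+\mathcal Cf$. Since $\Pi(\sigma_3-1)=0$, we have
$$P_+\sigma_3\boldsymbol\eta=f+P_+(P_+-\Pi)(\sigma_3-1)\boldsymbol\eta .$$
Proposition 4.4(a) then yields
$$i\partial_tf=(\mathcal H+\alpha)f+P_+\Big(\sum_{n+l=N}z^n\bar z^lG_{nl}-|\eta|^4\sigma_3\boldsymbol\eta+\mathcal E'\Big), \tag{6.3}$$
with $\|\mathcal E'\|_{H^1_\delta}\le C\varepsilon(|z|^N+\|\eta\|_{H^1_{-\delta}})$.

We also need the scalar form of (6.1). The function $v=e^{i\theta}\eta$ solves
$$i\partial_tv+\Delta v+|v|^4v=F,\qquad\|F\|_{H^1_{2\delta}}\le C\big(|z|^N+\|\eta\|_{H^1_{-\delta}}\big). \tag{6.4}$$

### 6.3. Space-time bounds

On $[0,T]$ define
$$Z=\|z^N\|_{L^2_t},\qquad S=\|\eta\|_{L^2_tH^1_{-\delta}},\qquad Y=\|\eta\|_{L^4_tL^\infty}.$$

**Lemma 6.2.** *If $\varepsilon$ is small, then $Z+S+Y\le C\varepsilon$ for every $T$.*

*Proof.* By continuity in $T$ we may assume that $Y\le1$.

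**Step 1) Smoothing.** Multiply (6.3) by $e^{i\int_0^t\alpha}$, which removes the term $\alpha f$. By (6.2), the functions $\zeta=e^{i\int_0^t\alpha}z^n\bar z^l$, $n+l=N$, satisfy
$$|i\dot\zeta-(n-l)\Omega\zeta|\le C\varepsilon\big(|z|^N+\|\eta\|_{H^1_{-\delta}}\big).$$
Put
$$g=f+\sum_{n+l=N}z^n\bar z^l\,R_+((n-l)\Omega)G_{nl},\qquad\Gamma=\|g\|_{L^2_tH^1_{-\delta}} .$$
Proposition 4.4(c) and linearity give $\Gamma\le C\varepsilon(1+Z+S)$. Also, $S\le C(Z+\Gamma)$. Hence
$$S\le C(\varepsilon+Z),\qquad\Gamma\le C\varepsilon(1+Z). \tag{6.5}$$

**Step 2) Mass flux.** For $(n,l)\ne(N,0)$ we have $(n-l)\Omega<\lambda_*$, so $R_+((n-l)\Omega)G_{nl}\in H^1$. For $(N,0)$, Lemmas 4.3 and 6.1 give
$$-R_+(N\Omega)G_{N0}=A_N-R(N\Omega)(1-P_+)\mathcal N_N\in A_N+H^1,$$
where the last resolvent is taken on the range of $1-P_+$.

Since $\lambda_*\notin\Sigma$, some $c_j$ is not zero. On the $j$-th half-line,
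$$\eta=c_jz^Ne^{ikx}+\sum_{n+l=N}z^n\bar z^ly_{nl}+\tilde g, \tag{6.6}$$
with fixed $y_{nl}\in H^1(\mathbb R^+)$ and $\|\tilde g\|_{L^2_tH^1_{-\delta}}\le C\Gamma$.

Let $\chi(x)=\chi_j(x-x_0)$. By (6.4),
$$\frac12\frac d{dt}\int\chi|\eta|^2=\operatorname{Im}\int\chi'\bar\eta\eta'+\operatorname{Im}\int\chi\bar vF .$$
Integrate over $[0,T]$. The left side contributes $O(\varepsilon^2)$, and the last term at most $Ce^{-\delta x_0}S(Z+S)$. Insert (6.6) in the remaining term, and recall that $\int\chi'=1$. We get
$$k|c_j|^2Z^2\le C\varepsilon^2+o(1)(Z^2+S^2)+C(x_0)\,\Gamma(Z+\Gamma),$$
where $o(1)\to0$ as $x_0\to\infty$, uniformly in $T$ and $\varepsilon$. Use (6.5), choosing first $x_0$ large and then $\varepsilon$ small. This gives $Z^2\le C\varepsilon^2+C\varepsilon Z$, so $Z+S\le C\varepsilon$.

**Step 3) Strichartz estimate.** On a fixed compact set, the $L^4_tL^\infty$ norm of $\eta$ is at most $C(\varepsilon S)^{1/2}\le C\varepsilon$. By (6.4), the odd extension of each $\chi_jv$ solves the linear Schrödinger equation on $\mathbb R$, with an odd source of size $O(\varepsilon)$ in $L^1_tL^2+L^2_tL^2_\delta$.

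For odd $h$, Plancherel's theorem in time gives
$$\int_{\mathbb R}|e^{it\partial_x^2}h(x)|^2dt=C\int_0^\infty\frac{\sin^2\sigma x}\sigma|\hat h(\sigma)|^2d\sigma\le C|x|\,\|h\|_{L^2}^2 .$$
By duality, for odd $G$,
$$\Big\|\int e^{-it\partial_x^2}G(t)\,dt\Big\|_{L^2}\le C\|G\|_{L^2_tL^2_\delta}. \tag{6.7}$$
The $L^4_tL^\infty$ Strichartz estimate, (6.7) and the Christ–Kiselev lemma [8] now give $Y\le C\varepsilon$. ∎

### 6.4. Scattering

Since $z^N\in L^2(0,\infty)$ and $\dot z$ is bounded, $z(t)\to0$. The function $v$ is bounded in $H^1$ and Lipschitz into $H^{-1}$, hence uniformly continuous into $L^\infty$. Since $v\in L^4_tL^\infty$, we get $\|v(t)\|_{L^\infty}\to0$.

Let $\Delta_0$ be the Laplacian with Dirichlet conditions at all vertices. By (6.7) and the decay just proved, there is $h\in L^2$, supported on the half-lines, with $\|v(t)-e^{it\Delta_0}h\|_{L^2}\to0$. The resolvents of $\Delta$ and $\Delta_0$ differ by an operator of finite rank. By the Kuroda–Birman theorem [21, Theorem XI.9], the wave operator exists on the absolutely continuous subspace of $\Delta_0$, which contains $h$. So $e^{-it\Delta}v(t)$ converges in $L^2$ to some $u_+$, and $\|u_+\|_{H^1}\le C\varepsilon$.

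To obtain convergence in $H^1$, let $P_>=\mathbf 1_{[L,\infty)}(-\Delta)$ with $L$ large. The range of $1-P_>$ carries equivalent $L^2$ and $H^1$ norms, so only $P_>e^{-it\Delta}v$ needs attention. Lemma A.1 and Kato's smoothness criterion [21, Theorem XIII.30] give
$$\Big\|\int e^{-it\Delta}P_>G(t)\,dt\Big\|_{L^2}\le C\|G\|_{L^2_tL^2_\delta}.$$
Commuting with $\Delta$ and interpolating, we get the same bound from $L^2_tH^1_\delta$ to $H^1$. In (6.4) we have $F\in L^2_tH^1_\delta$ and $|v|^4v\in L^1_tH^1$. Hence $e^{-it\Delta}v(t)\to u_+$ in $H^1$.

Finally, conservation of mass gives
$$\|u_0\|_{L^2}^2=M(\lambda(t))+\|u_+\|_{L^2}^2+o(1).$$
Since $M$ is strictly increasing, $\lambda(t)$ has a limit $\lambda_+$. As $u=e^{i\theta}U(\lambda,z)+v$, Theorem 1.1 follows. ∎

*Proof of Corollary 1.3.* The minimizers of [20, Proposition 5.1] have a fixed positive amount of mass in $K$. Their energy tends to zero as $\mu\uparrow\mu_{\mathbb R^+}$, by the proof of [20, Lemma 5.4]. By Lemma 3.3 they coincide with $\phi_{M^{-1}(\mu)}$ for $\mu$ close to $\mu_{\mathbb R^+}$. Proposition 1.2 and Theorem 1.1 complete the proof. ∎

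## Appendix A. Smoothing estimates

Here $\lambda$ is fixed, with $\Omega<\lambda/4$, and $R^0(\omega)=(\mathcal H^0-\omega)^{-1}$.

Conjugation by $e^{\gamma\rho}$ preserves the vertex conditions, and changes $\mathcal H$ by an operator of norm $O(|\gamma|)$ from $H^1$ to $L^2$. By a Neumann series, a uniform bound for $R(\omega):L^2\to H^1$ on a set of $\omega$ therefore persists from $L^2_\gamma$ to $H^1_\gamma$ when $|\gamma|$ is small. The same holds for $R^0$. This is the Combes–Thomas argument.

**Lemma A.1.** *Under (H), for each $\delta>0$, the norm of $(-\Delta-\omega)^{-1}:L^2_\delta\to L^2_{-\delta}$ tends to zero as $|\omega|\to\infty$ with $\operatorname{Im}\omega>0$.*

*Proof.* It suffices to take $\omega=k^2+i\sigma$ with $k\to\infty$ and $0<\sigma\le k^{1/2}$, since otherwise the distance to the spectrum diverges. Let $(-\Delta-\omega)f=F$ with $\|F\|_{L^2_\delta}=1$. Put $S=\|f\|_{L^\infty}$ and $k'=\sqrt\omega$, so that $0<\operatorname{Im}k'\le k^{-1/2}$.

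Integrating from infinity, we find $f=c_je^{ik'x}+f^\sharp$ on the $j$-th half-line, with $[f^\sharp]_k\le Ck^{-1}e^{-\delta x/2}$. Moreover,
$$\sigma\|f\|_{L^2}^2=\Big|\operatorname{Im}\int F\bar f\Big|\le CS,\qquad\sigma\|e^{ik'x}\|_{L^2(\mathbb R^+)}^2=\operatorname{Re}k'.$$
Hence $k|c_j|^2\le C(S+k^{-1})$. By (H),
$$S\le Ck^\beta\big(k^{-1/2}S^{1/2}+k^{-1}+k^{-1}\sigma S\big).$$
Since $\beta<1/2$, the last term is absorbed, and $S\le Ck^{2\beta-1}\to0$. ∎

*Proof of Proposition 4.4.* (a) On the line $\omega=\lambda/2+iy$, both $R$ and $R^0$ are $O((1+|y|)^{-1})$ on $L^2$, and $O((1+|y|)^{-1/2})$ from $L^2$ to $H^1$. These bounds persist with the weights $e^{\pm\delta\rho}$.

By the spectral theorem, $2P_+-1=\pi^{-1}\,\mathrm{p.v.}\!\int R\,dy$. Likewise $2\Pi-1=\pi^{-1}\,\mathrm{p.v.}\!\int R^0\,dy$. Thus
$$P_+-\Pi=-\frac1{2\pi}\int_{\mathbb R}RVR^0\,dy .$$
The integrand is $O((1+|y|)^{-3/2})$ from $L^2_{-\delta}$ to $H^1_\delta$, which proves (a). In particular, $P_+$ is bounded on $H^1_{\pm\delta}$.

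(b) For $\operatorname{Re}\omega\le\lambda/2$, the claim follows from the spectral theorem. For $\operatorname{Re}\omega\ge\lambda/2$, the operator $R(\omega)(1-P_+)$ is bounded and holomorphic on $H^1$, so we may consider $R(\omega)$ itself.

For $\operatorname{Im}\omega>0$ near a point of $[\lambda,\infty)$, the resolvent is given by Lemma 4.3 with $\gamma=\delta$ and $\kappa=\sqrt{\lambda-\omega}$, $\operatorname{Re}\kappa>0$. This gives the continuation. It also gives a bound $L^2_\delta\to L^2_{-\delta}$ for bounded $\omega$, including near $\omega=\lambda$. For large $\omega$ the same bound follows from Lemma A.1 and $R=R^0-R^0VR$.

Since $R$ commutes with $\mathcal H$, it is also uniformly bounded from $D_\delta$ to $D_{-\delta}$. Interpolation, with $[L^2,D]_{1/2}=H^1$, proves (b).

(c) By linearity we treat the four data separately. The estimate for $F_2$ follows from (b), by the Fourier–Laplace transform in time and Plancherel's theorem.

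For the initial datum, let $w=e^{-\delta\rho}$ and $W=(1-\Delta)^{-1}w(1-\Delta)w$. This operator is bounded from $H^1_{-\delta}$ to $H^1_\delta$, and $(Wh,h)_{H^1}=\|h\|^2_{H^1_{-\delta}}$. The solution of
$$i\partial_th=(\mathcal H^0-iW)h,\qquad h(0)=f(0),$$
therefore satisfies $2\|h\|^2_{L^2_tH^1_{-\delta}}\le\|f(0)\|_{H^1}^2$. The difference $e^{-it\mathcal H}f(0)-P_+h$ has zero initial datum and source $P_+(V+iW)h$, so the estimate for $F_2$ applies to it. The estimate for $F_1$ then follows by Minkowski's inequality.

For the source $\zeta G$, extend $\zeta$ by $\zeta(0)e^{(1-i\omega)t}$ for $t<0$, and by $\zeta(T)e^{-(1+i\omega)(t-T)}$ for $t>T$. This adds at most $C\|\zeta\|_{L^\infty}$ to $\|i\dot\zeta-\omega\zeta\|_{L^2}$. Let $f_1$ be the solution with source $\zeta P_+G$ that vanishes at $t=-\infty$. On $[0,T]$ it differs from the solution vanishing at $t=0$ by a homogeneous solution with datum $O(|\zeta(0)|)$, which is already controlled.

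For $0<\operatorname{Im}\tau<1$, the transform of $f_1+\zeta R_+(\omega)G$ is
$$\hat\zeta(\tau)\big(R_+(\omega)-R_+(\tau)\big)G .$$
By (b), its $H^1_{-\delta}$ norm is at most $C|\tau-\omega|\,|\hat\zeta(\tau)|$. Plancherel's theorem, with $\operatorname{Im}\tau\downarrow0$, completes the proof. ∎
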